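\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{theoremA}{Theorem 1A}
\newtheorem*{theoremB}{Theorem 1B}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Rh}{\widehat{\mathbb{R}}}
\newcommand{\Ch}{\widehat{\mathbb{C}}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\SB}{\mathbb{S}}
\newcommand{\SC}{\mathcal{S}}
\newcommand{\BC}{\mathcal{B}}
\newcommand{\PC}{\mathcal{P}}
\newcommand{\FC}{\mathcal{F}}
\newcommand{\HC}{\mathcal{H}}
\newcommand{\CC}{\mathcal{C}}

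\begin{document}

\title{Quasispheres, and Snowballs with less Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Meyer proved that snowballs built from fully symmetric generators are quasiballs. We show that invariance under a half-turn is enough if the generators are placed by a parity rule, and that arbitrary placements can destroy the conclusion. The extension step holds in general: for $n\ge3$, $n\neq4$, a quasisymmetric embedding $\SB^{n-1}\to\R^n$ extends to a quasiconformal map of $\R^n$ if and only if the complement of its image is uniform for loops.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Two Classes of Maps}
We call a homeomorphism $f$ of $\R^n$ \emph{$K$-quasiconformal} if
\begin{equation}\label{eq:qc}
\limsup_{r\to0}\frac{\max_{|z-x|=r}|f(z)-f(x)|}{\min_{|z-x|=r}|f(z)-f(x)|}\le K
\end{equation}
at every point $x$. Given a homeomorphism $\eta$ of $[0,\infty)$, an embedding $f$ between metric spaces is \emph{$\eta$-quasisymmetric} if
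\[
|x-a|\le t|x-b|\ \Longrightarrow\ |f(x)-f(a)|\le\eta(t)|f(x)-f(b)|.
\]
For self-maps of $\R^n$, $n\ge2$, these conditions are quantitatively equivalent \cite{He}. So the restriction of a quasiconformal map to any subset is quasisymmetric. A quasisymmetric map of a subset, however, need not have a quasiconformal extension.

\subsection{Quasispheres and Snowballs}
The images of the unit sphere and the unit ball under quasiconformal maps of $\R^n$ are called \emph{quasispheres} and \emph{quasiballs}. For $n=2$ they were characterized by Ahlfors \cite{Ah}. For $n\ge3$ there are two separate difficulties. One has to parametrize the surface quasisymmetrically, and one has to extend the parametrization to the ambient space. The first problem is treated for $2$-spheres by Bonk and Kleiner \cite{BK}; see also \cite{Nt}.

Meyer \cite{Me} solved both problems for \emph{snowballs}. These arise from the unit cube by repeatedly replacing each square of the boundary with a polyhedral disk, the \emph{generator}. His generators must have all eight symmetries of the square and must avoid one type of vertex. He asks whether the symmetry can be avoided, and he names the geometric characterization of quasispheres as the main open problem, one that seemed out of reach for $n\ge4$.

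For $n=3$ Hamilton \cite[Theorem 3]{Ha} announced that a quasisymmetrically parametrized sphere is a quasisphere precisely when its rescalings are precompact among flat spheres. That note refers to preprints for the proofs. We do not use it, and we claim no priority for a criterion of this kind in $\R^3$. We know of no such result in higher dimensions.

\subsection{Results and Outline}
In this paper a \emph{snowsphere} $\SC$ may be built from generators without any symmetry, chosen and placed separately on each square. All types of vertices are allowed. In each step the side-length of the squares is divided by an integer at most $N_{\max}$. The \emph{snowball} $\BC$ is the compact set enclosed by $\SC$.

Color the vertices of each approximating surface alternately even and odd. We call $\SC$ and $\BC$ \emph{balanced} if, in each step after the first, all squares are replaced in combinatorially the same way when seen from either of their even corners. The precise definitions are in Section \ref{sec:snow}.

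\begin{theorem}\label{thm:1}
Every balanced snowball is mapped onto the unit ball by a $K$-quasiconformal map of $\R^3$, where $K$ depends only on $N_{\max}$.
\end{theorem}

All snowballs of \cite{Me} are balanced. Generators that are merely invariant under the half-turn can always be placed in a balanced way. Even generators with no symmetry can be used, once their squares are cut into four; see Subsection \ref{sec:bal}. As in \cite{Me}, the proof has two parts.

\begin{theoremA}
Every balanced snowsphere admits an $\eta$-quasisymmetric map onto $\SB^2$, where $\eta$ depends only on $N_{\max}$.
\end{theoremA}

\begin{theoremB}
Let $\SC$ be any snowsphere, balanced or not. Every $\eta$-quasisymmetric map of $\SC$ onto $\SB^2$ extends to a $K$-quasiconformal map of $\R^3$, where $K=K(\eta,N_{\max})$.
\end{theoremB}

Theorem 1B is a case of a general characterization. By a \emph{disk} bounded by a loop we mean a continuous extension of the loop to the closed unit disk. Let $\Sigma\subset\R^n$ be compact and $c\ge1$. Then $\R^n\setminus\Sigma$ is \emph{$(1,c)$-uniform} if each loop $\gamma$ in it bounds a disk $D\subset\R^n\setminus\Sigma$ with
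\begin{equation}\label{eq:unif}
\diam D\le c\diam\gamma,\qquad \dist(x,\gamma)\le c\dist(x,\Sigma)\quad\text{for all }x\in D.
\end{equation}
This notion is due to Alestalo and to Heinonen and Yang; see \cite{AV,HY}.

\begin{theorem}\label{thm:2}
Let $n\ge3$, $n\ne4$. An embedding $f\colon\SB^{n-1}\to\R^n$ extends to a quasiconformal map of $\R^n$ if and only if $f$ is $\eta$-quasisymmetric and $\R^n\setminus f(\SB^{n-1})$ is $(1,c)$-uniform, for some $\eta$ and $c$. The extension can be chosen $K$-quasiconformal with $K=K(n,\eta,c)$.
\end{theorem}

In these dimensions the characterization of quasispheres is thereby reduced to the parametrization problem. For instance, Theorem \ref{thm:2} and \cite[Theorem 1.1]{BK} show that an Ahlfors $2$-regular topological sphere in $\R^3$ is a quasisphere if and only if it is linearly locally contractible and has $(1,c)$-uniform complement for some $c$.

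Finally, the symmetry hypothesis of \cite{Me} cannot simply be deleted.

\begin{theorem}\label{thm:3}
There are two generators, both symmetric in the planes $x_1=\frac12$ and $x_2=\frac12$, and a snowsphere using them in alternate steps, which is homeomorphic but not quasisymmetrically equivalent to $\SB^2$.
\end{theorem}

These generators are invariant under the half-turn, so a different placement of them gives a quasisphere by Theorem \ref{thm:1}.

Theorem 1A is proved in Section \ref{sec:unif}. In Section \ref{sec:flat} we obtain topological extensions that are controlled at one place and one scale. They are joined in Section \ref{sec:collar} to an extension controlled at all places and scales. Section \ref{sec:main} completes the proofs of Theorems \ref{thm:2}, 1B and \ref{thm:1}, and Section \ref{sec:ex} contains the proof of Theorem \ref{thm:3}.

\subsection{Notation}
The spheres $\Rh^n=\R^n\cup\{\infty\}$ and $\Ch=\SB^2$ carry the chordal metric. We identify $\R^{n-1}$ with $\R^{n-1}\times\{0\}$, and $\HH^\pm$ are the open half-spaces it bounds. Distances in the maximum norm are written $\dist_\infty$. Loops and disks are identified with their images where convenient. The constants in $\lesssim$, $\gtrsim$ and $\asymp$, and quantities called \emph{bounded}, depend only on $N_{\max}$ when we discuss snowspheres, and only on $n,\eta,c$ in the proof of Theorem \ref{thm:2}.

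\subsection{Three known Theorems}
An embedding $\Rh^{n-1}\to\Rh^n$ is \emph{flat} if it extends to a homeomorphism of $\Rh^n$. Its image $\Sigma$ is \emph{$1$-LCC} if each neighborhood $U$ of a point of $\Sigma$ contains a neighborhood $V$ such that all loops in $V\setminus\Sigma$ contract in $U\setminus\Sigma$.

\begin{theorem*}[Flatness theorem]
For $n\ge3$, $n\ne4$, an embedding $\Rh^{n-1}\to\Rh^n$ with $1$-LCC image is flat.
\end{theorem*}

Local flatness is due to Bing \cite{Bi} for $n=3$, and to \v{C}ernavski\u{\i} \cite{Ce} and Daverman \cite{Da} for $n\ge5$. Flatness follows from Brown's collaring and Schoenflies theorems \cite{Br}. See also \cite{DV}.

\begin{theorem*}[Effros \cite{Ef}]
If a Polish group acts continuously and transitively on a Polish space, then every orbit map $h\mapsto h\cdot x$ is open.
\end{theorem*}

The \emph{quasihyperbolic metric} $k_\Omega$ of a domain $\Omega\subsetneq\R^n$ is the length metric with density $1/\dist(x,\partial\Omega)$.

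\begin{theorem*}[Tukia--V\"ais\"al\"a {\cite[7.12]{TV}}]
Let $n\ne4$, and let $F\colon\Omega\to\Omega'$ be a homeomorphism of proper subdomains of $\R^n$. Suppose that $F$ and $F^{-1}$ have modulus of continuity $\omega$ in the quasihyperbolic metrics. Then there is a homeomorphism $\Phi\colon\Omega\to\Omega'$ with $k_{\Omega'}(\Phi,F)\le1$ that is $L$-bi-Lipschitz in these metrics, where $L=L(n,\omega)$.
\end{theorem*}

This theorem rests on work of Sullivan. The plan of first extending topologically and then approximating is that of \cite{TV2}.

\section{Snowspheres without Symmetry}\label{sec:snow}

\subsection{Generators}
The \emph{double pyramid} of the unit square $[0,1]^2\subset\R^3$ is
\[
\PC=\{x:|x_3|\le\min(x_1,1-x_1,x_2,1-x_2)\}.
\]
The double pyramid $\PC(Q)$ of any other square is defined by similarity. Write $\|t\|=\dist(t,\Z)$. If $Q$ is a square of the grid $\Z^3$ normal to $e_l$, then
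\begin{equation}\label{eq:pyr}
x\in\inte\PC(Q)\iff
\begin{cases}
\|x_l\|<\|x_i\|\text{ for }i\ne l,\text{ and}\\
\text{rounding }x_l\text{ gives a point of }Q.
\end{cases}
\end{equation}
Hence the pyramids of distinct grid squares have disjoint interiors. Other grid squares meet $\PC(Q)$ only in $\partial Q$.

For $N\ge2$, an \emph{$N$-generator} is a topological disk $G$ made of squares of the grid $\frac1N\Z^3$, whose boundary is $\partial[0,1]^2$ and whose other points lie in $\inte\PC$. These are conditions (i)--(iv) of \cite{Me}; conditions (v) and (vi) are omitted. Each square $q$ of $G$ satisfies
\begin{equation}\label{eq:nest}
\PC(q)\subset\PC\cap\{|x_3|\le\tfrac12-\tfrac1{2N}\}.
\end{equation}
Indeed, every vertex $v$ of $G$ off the boundary has $|v_3|\le\min(v_1,1-v_1,v_2,1-v_2)-\frac1N$. The square $q$ has such a corner, and the tips of $\PC(q)$ differ from it by $\frac1{2N}$ in each coordinate. Now use convexity.

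By the PL Schoenflies theorem, $G$ cuts $\PC$ into two balls. So a PL homeomorphism $[0,1]^2\to G$ fixing the boundary extends, by coning, to a homeomorphism of $\PC$ fixing $\partial\PC$ pointwise. For the \emph{flat} generator $G=[0,1]^2$ we take the identity.

\subsection{The Approximations and their Limit}
Fix integers $2\le N_j\le N_{\max}$, and put $\delta_j=(N_1\cdots N_j)^{-1}$, $\delta_0=1$ and $\kappa=1/(2N_{\max})$. Let $\SC_0=\partial[0,1]^3$. The surface $\SC_j$ consists of squares of the grid $\delta_j\Z^3$, the \emph{$j$-squares}. To get $\SC_{j+1}$, replace each $j$-square $Q$ by the image $G(Q)$ of some $N_{j+1}$-generator under some similarity taking $[0,1]^2$ to $Q$. Both choices may depend on $Q$.

The homeomorphisms of the pyramids combine to a homeomorphism $h_{j+1}$ of $\R^3$ with $h_{j+1}(\SC_j)=\SC_{j+1}$. It preserves the pyramid of each $j$-square and is the identity outside their interiors. So each $\SC_j$ is a topological sphere, which we orient by the outer normal. By \eqref{eq:nest} the unions in
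\[
\SC=\bigcap_j\ \bigcup_{Q\text{ a $j$-square}}\PC(Q)
\]
decrease. The set $\SC$ is the \emph{snowsphere}. It contains the edges of all $j$-squares and is the Hausdorff limit of the $\SC_j$. The \emph{snowball} is the union of $\SC$ and its bounded complementary components.

Each $x\in\SC$ has an \emph{address}: a sequence of $j$-squares $Q_j$ with $Q_{j+1}\subset G(Q_j)$ and $x\in\PC(Q_j)$ for all $j$. The points having an address that contains $Q$ form a compact set $X(Q)$. By \eqref{eq:nest},
\begin{equation}\label{eq:height}
\dist_\infty(x,Q_j)\le(\tfrac12-\kappa)\delta_j.
\end{equation}
So if $x'$ has address $(Q'_j)$, then
\begin{equation}\label{eq:sep}
|x-x'|\ge2\kappa\delta_j\ \text{ if }Q_j\cap Q_j'=\emptyset,\qquad |x-x'|\le3\delta_j\ \text{ otherwise}.
\end{equation}
A \emph{chain} is a sequence of $j$-squares in which consecutive ones meet.

\subsection{Balanced Snowspheres}\label{sec:bal}
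A vertex $v$ of $\SC_j$ is \emph{even} or \emph{odd} according to the parity of $(v_1+v_2+v_3)/\delta_j$. An isometry $Q\to Q'$ of $j$-squares is \emph{admissible} if it preserves orientation and parity. There are exactly two, and they differ by a half-turn.

\begin{definition}
The snowsphere is \emph{balanced} if for all $j\ge1$ and every admissible isometry $\iota\colon Q\to Q'$ of $j$-squares (possibly $Q=Q'$), the map $\iota|_{\partial Q}$ extends to an isomorphism of square complexes $\hat\iota\colon G(Q)\to G(Q')$.
\end{definition}

We take $\hat\iota$ to be isometric on each square. It is unique, since it is determined on one square after another, starting from the boundary. It need not come from an isometry of $\R^3$. Here are three examples.

\begin{enumerate}
\item[(a)] Each step uses one generator with all the symmetries of the square. Then every placement is balanced. This includes the snowspheres of \cite{Me}.
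\item[(b)] Each step uses one generator invariant under $x\mapsto(1-x_1,1-x_2,x_3)$. Place it so that $[0,1]^2\to Q$ preserves orientation and takes $0$ to an even corner. The result is balanced. Each copy may still point inwards or outwards.
\item[(c)] Let $G_1,G_2,\dots$ be any generators, taken from a finite set. Form $G_j^*$ by putting half-size copies of $G_j$ on the four quarters of the unit square, so that the quarter-turn permutes them. By (b), the generators $G_1,G_2^*,G_3^*,\dots$ give a balanced snowsphere. The same surfaces $\SC_j$ arise from $G_1,G_2,G_3,\dots$ when the squares of each $G_j$ are cut into four.
\end{enumerate}

\section{Uniformizing balanced Snowspheres}\label{sec:unif}

\subsection{Introduction}
In \cite{Me} neighboring tiles are conformal reflections of each other, and the tilings of successive levels are nested. We give up nesting and keep only the vertices in place. This is possible because the quotient of $\SC_j$ by the admissible isometries is a sphere with three marked points, which has no moduli. For a single subdivision rule, the use of rational maps and of rotational symmetry goes back to \cite{Me0,CFKP,CFP}. The use of an orbifold metric, and of Koebe's theorem on finitely many configurations, follows \cite{Me}.

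Throughout this section $\SC$ is balanced and $j\ge1$.

\subsection{Rational Maps}
Divide the unit square by the half-turn, and glue the two resulting boundary arcs by arclength, starting from the even corner. This gives a sphere. Identify it with $\Ch$, preserving orientation, so that the even corners, the odd corners, the center and the sides go to $0$, $1$, $\infty$ and $[0,1]$. Using this map on each $j$-square we obtain a branched covering
\[
\pi_j\colon\SC_j\to\Ch
\]
that is invariant under admissible isometries. Its local degree is $2$ at centers of squares, is the number of incident squares (at most $6$) at vertices, and is $1$ elsewhere. Put $\nu(0)=\nu(1)=60$, $\nu(\infty)=2$, and $\nu=1$ elsewhere. Then $\deg(\pi_j,x)$ divides $\nu(\pi_j(x))$.

\begin{lemma}\label{lem:rat}
There are orientation preserving homeomorphisms $f_j\colon\SC_j\to\Ch$ and rational maps $\beta_j,R_{j+1}$ with
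\[
\beta_j\circ f_j=\pi_j,\qquad\beta_{j+1}=R_{j+1}\circ\beta_j,\qquad f_{j+1}=f_j\ \text{ on the vertices of }\SC_j.
\]
The maps $R=R_{j+1}$ lie in a finite set depending only on $N_{\max}$. They have degree at least $2$, and $\nu(z)\deg(R,z)$ divides $\nu(R(z))$ for all $z$.
\end{lemma}

\begin{proof}
To get $f_1$ and $\beta_1$, pull back the complex structure by $\pi_1$ and uniformize. Suppose $f_j$ and $\beta_j$ are given.

Fix a $j$-square $Q$, and let $\iota$ be its half-turn. Then $\hat\iota$ is an orientation preserving involution of the disk $G(Q)$. So $Q\to Q/\iota$ and $G(Q)\to G(Q)/\hat\iota$ are double covers of disks, each branched at one point. Take a homeomorphism of the quotients that is the identity on the boundary and matches the branch points. It lifts to a homeomorphism $k\colon Q\to G(Q)$ that fixes $\partial Q$ and satisfies $k\iota=\hat\iota k$. Transport $k$ to the other squares by admissible isometries and their extensions. We get a homeomorphism $k\colon\SC_j\to\SC_{j+1}$, fixing all edges of $\SC_j$ pointwise, with $k\iota=\hat\iota k$ for every admissible $\iota$.

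Even vertices of $\SC_j$ are even in $\SC_{j+1}$. Since generators are connected, each $\hat\iota$ preserves parity as well as orientation, so $\pi_{j+1}\hat\iota=\pi_{j+1}$. On the edges of $\SC_j$, the map $\pi_{j+1}$ depends only on the distance to the even endpoint. Thus $\pi_{j+1}k$ is constant on the fibers of $\pi_j$, and
\[
\pi_{j+1}\circ k=r\circ\pi_j
\]
for an orientation preserving branched covering $r$ of $\Ch$. Its degree is the number of squares in $G(Q)$.

Let $z=\pi_j(x)$. If $z\notin\{0,1\}$, then $\nu(z)\deg(r,z)=\deg(\pi_{j+1},k(x))$, which divides $\nu(r(z))$. A generator has exactly one square at each of its four corners. So for $z\in\{0,1\}$ we have $\deg(r,z)=1$ and $r(z)\in\{0,1\}$, and the divisibility holds again.

By the uniformization theorem $r=R\circ\psi$, where $R$ is rational and $\psi$ is an orientation preserving homeomorphism fixing $0,1,\infty$. The divisibility passes to $R$. Any such $\psi$ is isotopic to the identity relative to these three points. As $\beta_j$ is unbranched over their complement, the isotopy lifts. This gives a homeomorphism $\tilde\psi$ with $\beta_j\tilde\psi=\psi\beta_j$ that fixes $\beta_j^{-1}\{0,1,\infty\}$ pointwise. Put $R_{j+1}=R$ and $f_{j+1}=\tilde\psi f_jk^{-1}$. Then $f_{j+1}=f_j$ on the vertices of $\SC_j$, and $R\beta_jf_{j+1}=r\pi_jk^{-1}=\pi_{j+1}$.

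All choices can be made once for each of the finitely many generators and surfaces $\SC_1$.
\end{proof}

Let $\sigma$ be the hyperbolic metric of the compact orbifold $(\Ch,\nu)$. For $R$ as in the lemma, $R^*\sigma$ is the hyperbolic metric of the orbifold with weights $\nu(R(z))/\deg(R,z)$. These are multiples of $\nu(z)$, so the identity is a holomorphic map from this orbifold to $(\Ch,\nu)$. It is not a local isometry, because the areas differ. By the Schwarz--Pick lemma and compactness, $R^*\sigma\ge\lambda\sigma$ with $\lambda=\lambda(N_{\max})>1$. Hence the length metrics $\sigma_j=\beta_j^*\sigma$ satisfy
\begin{equation}\label{eq:exp}
\sigma_{j+1}\ge\lambda\sigma_j.
\end{equation}
Each of them induces the usual topology of $\Ch$.

\subsection{The Shape of the Tiles}
The images of the $j$-squares under $f_j$ are the \emph{$j$-tiles}.

\begin{lemma}\label{lem:tiles}
Let $T,T'$ be $j$-tiles.
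\begin{enumerate}
\item The $\sigma_j$-diameter of $T$ is bounded. If $T$ and $T'$ have $\sigma_j$-distance at most $\ell$, they are joined by a chain of length $\lesssim\ell+1$.
\item In the chordal metric, $\diam T\asymp\diam T'$ if the tiles meet, and $\dist(T,T')\gtrsim\diam T$ if they do not. A corner of $T$ has distance $\gtrsim\diam T$ from every other corner of a $j$-tile.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $T=f_j(Q)$, and let $\St(A)$ be the union of the $j$-squares meeting a set $A$. The configuration $Q\subset\St(Q)\subset\St(\St(Q))$, with its orientation and parities, belongs to one of finitely many types. An isomorphism between two of the same type preserves the maps $\pi_j$. So it preserves the conformal structure and the metric pulled back from $(\Ch,\sigma)$.

(1) It follows that $T$ has bounded $\sigma_j$-diameter, and $\sigma_j$-distance $\gtrsim1$ from the complement of $f_j(\St(Q))$. The chain is obtained by cutting a path into short pieces.

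(2) For $j\le3$ there are only finitely many cases. Let $j\ge4$, and let $W$ be the component of $\inte\St(\St(Q))$ containing $\St(Q)$. It contains at most one vertex of the cube. So the conformal map $f_j|_W$ omits two points at distance $\gtrsim1$, namely the images under $f_1$ of two other vertices of the cube. After a rotation these are $\infty$ and a point $w$ with $|w|\lesssim1$.

Fix a smooth conformal metric on $W$ for each type. By Koebe's theorem, $f_j|_{\St(Q)}$ is bi-Lipschitz into $\mathbb{C}$ after a scaling, with bounded constant. Moreover $|f_j-w|$, and therefore $1+|f_j|^2$, varies only by a bounded factor on $\St(Q)$. So $f_j|_{\St(Q)}$ is also bi-Lipschitz up to scaling in the chordal metric. This proves all three claims, since a path from $T$ to a point outside $f_j(\St(Q))$ crosses $f_j(\partial\St(Q))$.
\end{proof}

\subsection{Proof of Theorem 1A}
Let $x\in\SC$ have address $(Q_j)$, and put $T_j=f_j(Q_j)$. A corner of $Q_j$ is joined to $Q_{j+1}$ by a bounded chain in $G(Q_j)$, and $f_j=f_{j+1}$ at this corner. So $T_j\cup T_{j+1}$ has bounded $\sigma_j$-diameter. By \eqref{eq:exp}, the $\sigma_j$-diameter of $T_i\cup T_{i+1}$ is $\lesssim\lambda^{j-i}$ for $i\ge j$. Thus the tiles $T_i$ converge to a point $f(x)$, and Lemma \ref{lem:tiles}(1) gives:
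\begin{equation}\label{eq:near}
\parbox{0.8\textwidth}{every $j$-tile that contains $f(x)$, or meets some $T_i$ with $i\ge j$, is joined to $T_j$ by a bounded chain.}
\end{equation}
If $|x-x'|<2\kappa\delta_j$, then $Q_j$ meets $Q_j'$ by \eqref{eq:sep}, so $\sigma_1(f(x),f(x'))\lesssim\lambda^{-j}$. Hence $f$ is independent of the address and continuous. It agrees with $f_j$ on the vertices of $\SC_j$, so its image is dense, and $f$ is onto.

Fix an address for each point, and put $r_j(x)=\diam T_j$. Let $v,w$ be two corners of $Q_j$. By Lemma \ref{lem:tiles}(2), both $r_j(x)$ and $r_{j+1}(x)$ are comparable to $|f(v)-f(w)|$. Together with \eqref{eq:near} this yields
\begin{equation}\label{eq:r}
r_{j+1}(x)\asymp r_j(x),\qquad r_i(x)\lesssim r_j(x)\quad\text{for }i\ge j.
\end{equation}

For $x\ne x'$, let $j=j(x,x')\ge1$ be the least index with $Q_j\cap Q_j'=\emptyset$. Then $|x-x'|\asymp\delta_j$ by \eqref{eq:sep}. We claim that
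\begin{equation}\label{eq:dist}
|f(x)-f(x')|\asymp r_j(x).
\end{equation}
By minimality, $Q_j$ and $Q'_j$ are joined by a bounded chain. So \eqref{eq:near} and Lemma \ref{lem:tiles}(2) give the upper bound. A chain from $Q_{j+k}$ to $Q'_{j+k}$ has length $\gtrsim|x-x'|/\delta_{j+k}\gtrsim2^k$. By \eqref{eq:near} there is therefore a bounded $k$ for which $f(x)$ and $f(x')$ lie in disjoint $(j+k)$-tiles. The distance of these tiles is $\gtrsim r_{j+k}(x)\asymp r_j(x)$. This proves \eqref{eq:dist}, and in particular $f$ is a homeomorphism.

If $0<|x-y|\le|x-z|$, then $j(x,y)\ge j(x,z)-k_0$ with $k_0$ bounded. By \eqref{eq:r} and \eqref{eq:dist}, $|f(x)-f(y)|\lesssim|f(x)-f(z)|$. For a homeomorphism between connected doubling spaces this implies quasisymmetry, quantitatively \cite[Theorem 10.19]{He}. \qed

\section{Compact Families of flat Embeddings}\label{sec:flat}

In this section and the next, $n\ge3$ and $n\ne4$. Spaces of maps into $\Rh^n$ carry the uniform topology.

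\subsection{Passing to Limits}
We first put \eqref{eq:unif} in a M\"obius invariant form, as Martio \cite{Ma} did for ordinary uniform domains. Let $\chi$ be the chordal metric. For $y\in\Rh^n$ put
\[
d_y(a,b)=\frac{\chi(a,b)}{\chi(a,y)\chi(b,y)}.
\]
Up to a constant factor, this is the Euclidean distance after $y$ has been sent to $\infty$ by a M\"obius map. For finite points it is also a constant multiple of $|a-b|/(|a-y||b-y|)$. We say that a compact set $\Sigma\subset\Rh^n$ has property $(U_c)$ if each loop $\gamma$ in $\Rh^n\setminus\Sigma$ bounds a disk $D\subset\Rh^n\setminus\Sigma$ with
\[
\diam_{d_y}D\le c\diam_{d_y}\gamma\quad\text{for all }y\in\Sigma.
\]
This property is M\"obius invariant.

\begin{lemma}\label{lem:U}
\begin{enumerate}
\item If $\Sigma\subset\R^n$ is compact and its complement is $(1,c)$-uniform, then $\Sigma$ has property $(U_{12c^2})$.
\item Let $g_k,g\colon\Rh^{n-1}\to\Rh^n$ be embeddings with $g_k\to g$. If the images $\Sigma_k$ of the $g_k$ have property $(U_c)$, then $g$ is flat.
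\end{enumerate}
\end{lemma}

\begin{proof}
We need only consider nonconstant loops.

(1) Let $D$ be as in \eqref{eq:unif}, $x\in D$ and $y\in\Sigma$. Choose $a\in\gamma$ nearest to $x$, and $b\in\gamma$ with $|a-b|\ge\frac12\diam\gamma$. Then $|x-a|\le c|x-y|$ and $|x-a|\le2c|a-b|$, so
\[
\frac{d_y(x,a)}{d_y(a,b)}\le\frac{|x-a|\,(|a-b|+|x-a|+|x-y|)}{|x-y|\,|a-b|}\le5c^2.
\]
Thus $\diam_{d_y}D\le11c^2\diam_{d_y}\gamma$. A loop through $\infty$ is first moved off $\infty$ by an arbitrarily small homotopy.

(2) Let $\gamma$ be a loop missing the image $\Sigma$ of $g$. For large $k$ it has chordal distance at least some $d>0$ from $\Sigma_k$, and it bounds a disk $D_k$ as in $(U_c)$. For $x\in D_k$, $y\in\Sigma_k$ and $a\in\gamma$,
\[
\frac1{\chi(x,y)}\le\frac1{\chi(a,y)}+d_y(x,a)\le\frac1d+\frac{2c}{d^2}.
\]
So $D_k$ stays a fixed distance from $\Sigma_k$. For large $k$ it misses $\Sigma$, and $d_{g(\xi)}/d_{g_k(\xi)}$ is close to $1$ on $D_k$, uniformly in $\xi$. Hence $\Sigma$ has property $(U_{2c})$.

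Given $p\in\Sigma$, apply this with a fixed $y\in\Sigma\setminus\{p\}$. We see that small loops near $p$ bound small disks missing $\Sigma$. So $\Sigma$ is $1$-LCC, and the flatness theorem applies.
\end{proof}

\subsection{Equicontinuous Extensions}

\begin{lemma}\label{lem:lift}
For every compact set $\FC$ of flat embeddings there is a compact set $\HC$ of orientation preserving homeomorphisms of $\Rh^n$ whose restrictions to $\Rh^{n-1}$ are exactly the members of $\FC$.
\end{lemma}

The main point is that nearby flat embeddings differ by a small ambient homeomorphism. This is known \cite{Cr,PS}; we derive the form we need from Effros' theorem.

\begin{proof}
The embeddings form a $G_\delta$ set in the space of continuous maps $\Rh^{n-1}\to\Rh^n$. Let $O_\epsilon$ be the set of embeddings whose complementary components $\Omega_1,\Omega_2$ admit continuous maps $r_i\colon\overline\Omega_i\to\Omega_i$ moving points less than $\epsilon$.

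This set is open. Given $g\in O_\epsilon$, extend $r_i$ with the same properties to a closed neighborhood $A_i$ of $\overline\Omega_i$. Choose continua $K_i\subset\Omega_i$ containing $r_i(A_i)$ and $\Rh^n\setminus A_{3-i}$. An embedding close to $g$ is homotopic to $g$ in the complement of $K_1\cup K_2$. By the invariance of linking numbers its image separates $K_1$ from $K_2$. The complementary component containing $K_i$ then has its closure in $A_i$, so $r_i$ serves for it too.

Flat embeddings clearly lie in every $O_\epsilon$. Conversely, let $g$ lie in every $O_\epsilon$, and let $\Sigma$ be its image. Since $\Sigma$ is a neighborhood retract, so is $\overline\Omega_i$. Hence a small loop $\gamma\subset\Omega_i$ near $\Sigma$ bounds a small disk in $\overline\Omega_i$. Apply $r_i$ with $\epsilon<\dist(\gamma,\Sigma)$, and join $\gamma$ to $r_i\gamma$ by short geodesics. This gives a small disk in $\Omega_i$. So $\Sigma$ is $1$-LCC and $g$ is flat.

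Thus the flat embeddings form a $G_\delta$ set, hence a Polish space. The homeomorphism group of $\Rh^n$ acts on it transitively. By Effros' theorem the restriction map $h\mapsto h|_{\Rh^{n-1}}$ is open.

Fix a complete metric on the group. By openness and the compactness of $\FC$, we can successively choose sets $Y_1\supset Y_2\supset\cdots$, where $Y_k$ is a finite union of open balls of radius at most $2^{-k}$, and the restrictions of the members of $Y_k$ cover $\FC$. The set $Y=\bigcap\overline{Y_k}$ is compact. Each $g\in\FC$ has extensions $h_k\in Y_k$. This sequence is totally bounded, so $g$ has an extension in $Y$. Finally, keep only the members of $Y$ whose restriction lies in $\FC$, and precompose the orientation reversing ones with the reflection in $\Rh^{n-1}$.
\end{proof}

\section{Constructing the Extension}\label{sec:collar}

\subsection{Normalization}
Fix $\eta$ and $c$. Consider the $\eta$-quasisymmetric embeddings $g\colon\R^{n-1}\to\R^n$ with $g(0)=0$ and $|g(e_1)|=1$, extended by $g(\infty)=\infty$. They form a compact set, by the Arzel\`a--Ascoli theorem and the bound $|g(x)|\ge1/\eta(1/|x|)$. Let $\FC$ be the closure of the set of those whose image has property $(U_c)$. Its members are flat by Lemma \ref{lem:U}. Let $\HC$ be given by Lemma \ref{lem:lift}.

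For $g\in\FC$ put $\Omega_g^\pm=E(\HH^\pm)$, where $E$ is an orientation preserving homeomorphism extending $g$. This does not depend on $E$. For $x\in\R^{n-1}$ and $t>0$ put $\rho(x,t)=|g(x+te_1)-g(x)|$. Then
\begin{equation}\label{eq:rho}
\rho(x,st)\le\eta(s)\rho(x,t),\qquad\rho(x,t)\le\eta\Big(\frac t{|x-y|}\Big)|g(x)-g(y)|.
\end{equation}
If a map $F$ agrees with $g$ on $\R^{n-1}$, we write
\[
F^{x,t}(z)=\frac{F(x+tz)-g(x)}{\rho(x,t)}.
\]
The family $\FC$ is invariant under $g\mapsto g^{x,t}$. In this section maps between subsets of $\R^n$ carry the topology of locally uniform convergence. We will use a standard consequence of degree theory:
\begin{equation}\label{eq:deg}
\parbox{0.8\textwidth}{if continuous injections $u_i$ of an open set $O\subset\R^n$ into $\R^n$ converge to an injection $u$, then each point of $u(O)$ has a neighborhood that lies in $u_i(O)$ for all large $i$.}
\end{equation}

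\subsection{Collars at one Scale}
A member of $\HC$ is controlled only near the origin. We now make a collar that is controlled along the whole hyperplane, by running Connelly's proof of the collaring theorem \cite{Co} with parameters.

\begin{lemma}\label{lem:collar}
There is a compact family $\CC$ of continuous injections $\zeta\colon\R^{n-1}\times[-1,1]\to\R^n$ with the following properties.
\begin{enumerate}
\item The restrictions $g=\zeta|_{\R^{n-1}}$ are exactly the members of $\FC$, and $\zeta$ maps points of $\HH^\pm$ into $\Omega_g^\pm$.
\item If $\zeta\in\CC$ and $x\in\R^{n-1}$, then $\zeta^{x,1}\in\CC$.
\end{enumerate}
\end{lemma}

\begin{proof}
A \emph{system} consists of a map $g\in\FC$ and homeomorphisms $E_v$ of $\R^n$, $v\in\Z^{n-1}$, that extend $g$ and satisfy $E_v^{v,1}\in\HC$. Every $g\in\FC$ occurs in a system. The systems form a compact space, being a closed subset of $\FC\times\HC^{\Z^{n-1}}$.

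Let $A_v=v+[-1,1]^{n-1}\times[-2,2]$. Since $\HC$ is compact, $E_v(A_v)$ lies in a ball about $g(v)$ of radius $\lesssim\rho(v,1)$. By \eqref{eq:rho} there is an integer $M\ge3$, independent of the system, such that this radius is at most $\frac13|g(v)-g(w)|$ whenever $|v-w|\ge M$. For such $v,w$ the sets $E_v(A_v)$ and $E_w(A_w)$ are disjoint. Taking $w=0$, we also see that $E_v(A_v)\to\infty$ as $v\to\infty$, uniformly over all systems.

Let $\Lambda_1,\dots,\Lambda_m$ be the cosets of $M\Z^{n-1}$ in $\Z^{n-1}$. The functions
\[
\varphi_v(x)=\prod_i\max(1-|x_i-v_i|,0)
\]
form a partition of unity on $\R^{n-1}$. Put $\psi_k=\sum_{v\in\Lambda_k}\varphi_v$. The map
\[
p_v(x,s)=\big(x,\ s+\varphi_v(x)\max(1-|s|/2,0)\big)
\]
is a homeomorphism of $\R^n$ supported in $A_v$. Let $q_k$ equal $E_vp_vE_v^{-1}$ on $E_v(A_v)$ for $v\in\Lambda_k$, and the identity elsewhere. By the previous paragraph, $q_k$ is a homeomorphism depending continuously on the system. With $\Omega=\Omega_g^+$, it maps $\overline\Omega$ onto $\overline\Omega\setminus\Delta_k$, where
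\[
\Delta_k=\bigcup_{v\in\Lambda_k}\{E_v(x,s):0\le s<\varphi_v(x)\}.
\]

Starting with $\zeta_0=g$, define $\zeta_k$ on $\{(x,s):0\le s\le\psi_1(x)+\dots+\psi_k(x)\}$ by
\[
\zeta_k(x,s)=
\begin{cases}
E_v(x,s)&\text{if }s<\varphi_v(x)\text{ for some }v\in\Lambda_k,\\
q_k\big(\zeta_{k-1}(x,s-\psi_k(x))\big)&\text{if }s\ge\psi_k(x).
\end{cases}
\]
Inductively $\zeta_k(x,0)=g(x)$. The two formulas agree on the common boundary of their domains, because $q_k(g(x))=E_v(x,\varphi_v(x))$ for $x\in A_v\cap\R^{n-1}$ and $v\in\Lambda_k$. The first is injective with values in $\Delta_k$. The second is, inductively, injective with values in $\overline\Omega\setminus\Delta_k$. So $\zeta_k$ is a continuous injection into $\overline\Omega$, and it depends continuously on the system.

The map $\zeta_m$ is defined on $\R^{n-1}\times[0,1]$. The mirror construction in $\HH^-$, with the same maps $E_v$, completes it to a map $\zeta$ on $\R^{n-1}\times[-1,1]$. Let $\CC$ consist of all $\zeta^{x,1}$, where $\zeta$ comes from a system and $x\in\R^{n-1}$. Then (1) and (2) hold. For $w\in M\Z^{n-1}$ the map $\zeta^{w,1}$ comes from the system $(E_{v+w}^{w,1})_v$. So it suffices to take $x\in[0,M]^{n-1}$, and $\CC$ is compact.
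\end{proof}

By compactness, \eqref{eq:deg} and property (2), there are $a,b>0$ such that
\begin{equation}\label{eq:ab}
|\zeta(x,s)-g(x)|\le b\rho(x,1),\qquad B\big(g(x),a\rho(x,1)\big)\subset\zeta\big(\R^{n-1}\times(-\tfrac12,\tfrac12)\big)
\end{equation}
for all $\zeta\in\CC$ and all $x,s$. By \eqref{eq:rho}, $\rho(x,1)/|g(x)|\to0$ as $x\to\infty$. So $\zeta(x,s)\to\infty$ as $x\to\infty$, uniformly in $\zeta$ and $s$. In particular each $\zeta$ is a closed embedding.

\subsection{Joining the Scales}

\begin{lemma}\label{lem:solid}
For each $g\in\FC$ there is a homeomorphism $F\colon\HH^+\to\Omega_g^+$ with
\begin{equation}\label{eq:F}
|F(x,t)-g(x)|\asymp\dist\big(F(x,t),g(\R^{n-1})\big)\asymp\rho(x,t).
\end{equation}
Both $F$ and $F^{-1}$ are uniformly continuous in the quasihyperbolic metrics, with a modulus depending only on $n,\eta,c$. The same holds for $\HH^-$ and $\Omega_g^-$.
\end{lemma}

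\begin{proof}
Choose $0<\mu<\frac12$ with $b\eta(\mu)<a$, and put $t_j=\mu^j$ for $j\in\Z$. A \emph{tower} over $g\in\FC$ is a sequence of extensions $\zeta_j\colon\R^{n-1}\times[-t_j,t_j]\to\R^n$ of $g$ with $\zeta_j^{0,t_j}\in\CC$. There is a tower over every $g$, and the space of all towers is compact. Put $\Omega=\Omega_g^+$ and
\[
Z_j=\zeta_j\big(\R^{n-1}\times(-t_j/2,t_j/2)\big).
\]
Since $b\rho(x,t_{j+1})<a\rho(x,t_j)$, \eqref{eq:ab} shows that the whole image of $\zeta_{j+1}$ lies in $Z_j$. It also shows that $\bigcup Z_j=\R^n$. If $z\in\bigcap Z_j$, there are points $x_j$ with $|z-g(x_j)|\le b\eta(t_j)\rho(x_j,1)$. These remain in a compact set as $j\to\infty$, because $\rho(x,1)=o(|g(x)|)$. Hence $\bigcap Z_j=g(\R^{n-1})$.

Let $p_j$ be the homeomorphism of $\R^n$ that acts only on the last coordinate $s$, fixes all $|s|\ge t_j$, sends $0$ to $t_j/2$, and is affine on the two intervals between. Let $q_j=\zeta_jp_j\zeta_j^{-1}$ on the image of $\zeta_j$, and let $q_j$ be the identity elsewhere. Then $q_j$ is a homeomorphism of $\R^n$ with $q_j(\overline\Omega)=\overline\Omega\setminus Z_j$. Define
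\[
F=q_{j+1}\circ\zeta_j\circ p_{j+1}^{-1}\quad\text{on }\R^{n-1}\times[t_{j+1}/2,t_j/2].
\]
On the top of this slab $F=\zeta_j$. On the bottom, $F(x,t_{j+1}/2)=q_{j+1}(g(x))=\zeta_{j+1}(x,t_{j+1}/2)$. So $F$ is well defined and continuous on $\HH^+$. It maps the slab without its top bijectively onto $\Omega\cap Z_j\setminus Z_{j+1}$. These sets partition $\Omega$. Thus $F$ is a homeomorphism onto $\Omega$, by invariance of domain.

Next, $q_j$ depends continuously on the tower, and hence so does $F$. To see this, take a convergent sequence of towers $(\zeta_{j,i})_j$, with maps $q_{j,i}$, and points $z_i\to z$. After passing to a subsequence there are two cases. If $z_i=\zeta_{j,i}(w_i)$ for all $i$, then $(w_i)$ has a convergent subsequence, and $q_{j,i}(z_i)\to q_j(z)$ along it. If no $z_i$ is in the image of $\zeta_{j,i}$, then by \eqref{eq:deg} the point $z$ is not in the image of the open slab under $\zeta_j$. In that case $q_{j,i}(z_i)=z_i\to z=q_j(z)$.

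Put $F=g$ on $\R^{n-1}$. Then $F^{x,t_j}$ is the map belonging to the tower $(\zeta_{j+l}^{x,t_j})_{l\in\Z}$. So every $F^{x,t}$ is of the form $\tilde F^{0,\tau}$, where $\tilde F$ belongs to a tower and $\tau\in[\mu,1]$. Therefore all pairs $(g^{x,t},F^{x,t}|_{\HH^+})$ lie in one compact family of pairs $(\tilde g,u)$, in which $\tilde g\in\FC$ and $u\colon\HH^+\to\Omega_{\tilde g}^+$ is a homeomorphism.

On this family $|u(e_n)|$ and $\dist(u(e_n),\tilde g(\R^{n-1}))$ are continuous and positive. This gives \eqref{eq:F}. The maps $u$ are equicontinuous at $e_n$. By \eqref{eq:deg}, for each $0<\epsilon<1$ all the sets $u(B(e_n,\epsilon))$ contain a ball of a fixed radius about $u(e_n)$. Since similarities preserve quasihyperbolic metrics, the last two statements give the uniform continuity of $F$ and $F^{-1}$.
\end{proof}

\section{Proof of the main Theorems}\label{sec:main}

\subsection{Proof of Theorem \ref{thm:2}}\label{sec:pf2}
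\emph{Necessity.} A quasiconformal map $\Phi$ of $\R^n$ is $\eta$-quasisymmetric for some $\eta$. If $D,\gamma,\Sigma$ satisfy \eqref{eq:unif}, their images satisfy it with $2\eta(c)$ in place of $c$. So it is enough to treat $\Sigma=\SB^{n-1}$.

Let $d=\diam\gamma$. If $\dist(\gamma,\Sigma)\ge2d$, take the cone over $\gamma$ from one of its points. Otherwise move $\gamma$ radially away from $\Sigma$, to the sphere of radius $1+3d$ or $\max(1-3d,0)$. That sphere has distance $\gtrsim d$ from $\Sigma$. As $n\ge3$, the new loop contracts in a subset of it of diameter $\lesssim d$. The resulting disk satisfies \eqref{eq:unif}.

\smallskip
\emph{Sufficiency.} Choose M\"obius maps $A,B$ with $B(\Rh^{n-1})=\SB^{n-1}$ such that $g=AfB$ fixes $0$ and $\infty$, and $|g(e_1)|=1$. Quasisymmetric maps distort cross-ratios in a controlled way, and maps with this property that fix $\infty$ are quasisymmetric \cite{Va}. Together with Lemma \ref{lem:U}(1) this shows that $g\in\FC$, for parameters depending only on $\eta$ and $c$.

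Apply the theorem of Tukia and V\"ais\"al\"a to the two maps of Lemma \ref{lem:solid}. The new maps, together with $g$, form a bijection $\Phi$ of $\R^n$. They still satisfy \eqref{eq:F}, since they are within quasihyperbolic distance $1$ of the old ones. Off $\R^{n-1}$, \eqref{eq:qc} holds with $K=L^2$.

Now let $y\in\R^{n-1}$, $z=(x,\pm t)$ and $r=|z-y|>0$. We claim that
\begin{equation}\label{eq:bdry}
|\Phi(z)-g(y)|\asymp\rho(y,r).
\end{equation}
For $t=0$ this is quasisymmetry. For $t>0$ let
\[
m=\max\{|g(x)-g(y)|,\ |g(x+te_1)-g(y)|\}.
\]
The larger of $|x-y|$ and $|x+te_1-y|$ lies between $r/3$ and $2r$, so $m\asymp\rho(y,r)$. By \eqref{eq:F}, $|\Phi(z)-g(x)|\lesssim\rho(x,t)\le2m$, which gives the upper bound. Again by \eqref{eq:F}, both $|\Phi(z)-g(x)|$ and $\rho(x,t)$ are $\lesssim|\Phi(z)-g(y)|$. So $m\lesssim|\Phi(z)-g(y)|$, and \eqref{eq:bdry} follows. Thus $\Phi$ is continuous, hence a homeomorphism, and satisfies \eqref{eq:qc} everywhere with bounded $K$.

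The map $\Psi=A^{-1}\Phi B^{-1}$ is a quasiconformal map of $\Rh^n$ extending $f$. It remains to make it fix $\infty$. Precomposing with the inversion in $\SB^{n-1}$ if necessary, we may assume that $w=\Psi^{-1}(\infty)$ lies outside the closed unit ball. Suppose $w\ne\infty$. Choose $u_1=w/|w|$ and $u_2,u_3\in\SB^{n-1}$ at mutual distances at least $1$. The map $\Psi$ takes the cross-ratio
\[
\frac{|w-u_1||u_2-u_3|}{|w-u_2||u_1-u_3|}\le2(|w|-1)\qquad\text{to}\qquad\frac{|f(u_2)-f(u_3)|}{|f(u_1)-f(u_3)|}\ge\frac1{\eta(2)}.
\]
Hence $|w|-1\gtrsim1$. So there is a quasiconformal map of bounded dilatation that is the identity on the unit ball and takes $\infty$ to $w$. Precomposing $\Psi$ with it finishes the proof. \qed

\subsection{Loops outside a Snowsphere}

\begin{lemma}\label{lem:snowU}
The complement of every snowsphere is $(1,c)$-uniform, where $c=c(N_{\max})$.
\end{lemma}

\begin{proof}
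\emph{Pushing away from $\SC_j$.} Put $d_j(x)=\min(\dist_\infty(x,\SC_j),\delta_j/2)$ and $W_j=\{d_j=\delta_j/2\}$. The map $h_{j+1}$ is the identity on $W_j$, and $\dist(W_j,\SC)\ge\kappa\delta_j$ by \eqref{eq:height}. For $s\ge1$ define
\[
\theta_s(k+t)=k+\operatorname{sign}(t)\min(s|t|,\tfrac12),\qquad k\in\Z,\ |t|\le\tfrac12.
\]
Let $\Theta^j_s$ apply $t\mapsto\delta_j\theta_s(t/\delta_j)$ to each coordinate. Then $\Theta^j_1$ is the identity, and $\Theta_s^j$ moves points less than $\delta_j$. Grid squares are products of grid intervals and grid points, so
\[
d_j(\Theta^j_s(x))=\min(s\,d_j(x),\delta_j/2).
\]
Thus $\Theta^j_s$ maps $W_j$ into itself, and for large $s$ it moves any given compact subset of $\R^3\setminus\SC_j$ into $W_j$. Consequently:
\begin{equation}\label{eq:push}
\parbox{0.8\textwidth}{a homotopy in $\R^3\setminus\SC_j$ between loops in $W_j$, or a contraction of such a loop, can be replaced by one in $W_j$ that lies within distance $\delta_j$ of it.}
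\end{equation}

\emph{Passing to coarser levels.} Let $\gamma$ be a loop in $\R^3\setminus\SC$ of diameter $d>0$. If $\dist(\gamma,\SC)\ge2d$, we use a cone as before. So assume $\gamma\subset B(y,3d)$ with $y\in\SC$.

For large $m$ the loop $\gamma_m=\gamma$ lies in $W_m$. Given $\gamma_{j+1}\subset W_{j+1}$, consider $h_{j+1}\Theta^j_sh_{j+1}^{-1}\gamma_{j+1}$ for $s\ge1$. This is a homotopy in $\R^3\setminus\SC_{j+1}$ that moves points at most $4\delta_j$, and for large $s$ it reaches a loop $\gamma_j\subset W_j$. By \eqref{eq:push} we may move the homotopy into $W_{j+1}$. By induction, $\gamma_j$ lies within $8\delta_j$ of $\gamma$. The homotopy lies within $9\delta_j$ of $\gamma$, and at distance at least $\kappa\delta_{j+1}$ from $\SC$.

Let $j$ be the largest index with $\delta_j\ge d$, or $j=0$ if $d>1$. We may take $m\ge j$. Since $\delta_j\lesssim d$, the homotopy from $\gamma$ to $\gamma_j$ obeys \eqref{eq:unif}. It remains to contract $\gamma_j$. Fix $k$ with $11\cdot2^{-k}\le\kappa/4$.

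\emph{Case 1: $j\ge k$.} Put $i=j-k$, so that $\gamma_j\subset B(y,\kappa\delta_i/4)$. Choose coordinates in which the $i$-square of an address of $y$ is $[0,1]^2$ and $0\le y_1,y_2\le\frac12$. Then $|y_3|\le\frac12-\kappa$. Suppose that a point $x\in\gamma_j$ lies in $\inte\PC(Q)$, where $Q$ is an $i$-square normal to $e_l$. By \eqref{eq:pyr}, $\|x_l\|\le\|x_3\|\le\frac12-\frac34\kappa$. All coordinates of $x$ have modulus at most $\frac12+\frac14\kappa$. So $x_l$ rounds to $0$, the square $Q$ contains the origin, and $\inte\PC(Q)\subset U:=(-1,1)^3$.

The map $h=h_j\circ\dots\circ h_{i+1}$ preserves the pyramid of each $i$-square and is the identity outside their interiors. Hence $h^{-1}\gamma_j\subset U\setminus\SC_i$. The set $\SC_i\cap U$ is the open cone over a Jordan curve in $\partial U$, so both components of $U\setminus\SC_i$ are simply connected. Thus $\gamma_j$ contracts in $h(U)\setminus\SC_j$. In the original coordinates this set has diameter $\lesssim\delta_i\lesssim\delta_j$. By \eqref{eq:push}, $\gamma_j$ contracts in $W_j$ within distance $\lesssim\delta_j$ of $\gamma$, as required.

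\emph{Case 2: $j<k$.} Now $d\gtrsim1$, so we may continue down to $\gamma_0$. The surface $\SC_0$ is the image of $\SB^2$ under a bi-Lipschitz map of $\R^3$. By Subsection \ref{sec:pf2}, $\gamma_0$ bounds a disk satisfying \eqref{eq:unif} with respect to $\SC_0$. Move it into $W_0$ by \eqref{eq:push}. The new disk has diameter $\lesssim d$, and its points satisfy
\[
\dist(x,\gamma)\lesssim1+\dist(x,\SC_0)\lesssim\dist(x,\SC).\qedhere
\]
\end{proof}

\subsection{Proof of Theorems 1B and \ref{thm:1}}
Let $f\colon\SC\to\SB^2$ be a quasisymmetric homeomorphism. Then $f^{-1}$ is quasisymmetric, quantitatively. By Lemma \ref{lem:snowU} and Theorem \ref{thm:2} it extends to a quasiconformal map of $\R^3$. The inverse of this map extends $f$, which proves Theorem 1B. It takes $\BC$ onto the closed unit ball, so Theorem \ref{thm:1} follows from Theorem 1A. \qed

\section{A Snowsphere that is not a Quasisphere}\label{sec:ex}

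Abstract spheres with parallel flaps can fail to be quasisymmetric to $\SB^2$; see \cite{BM}. We imitate the flaps by ridges, and use flat steps to prepare a test function for them.

\subsection{Two Generators}
A \emph{datum} on a square is a real function on its corners. It is \emph{axial} if it is constant on each of two opposite sides. An \emph{extension} of a datum on $[0,1]^2$ to a generator is a function $u$ on the vertices of the generator that interpolates the datum affinely along each side of $[0,1]^2$. Its \emph{energy} is $\sum_q(\osc_qu)^2$. Here $q$ runs over the small squares, and $\osc_q$ is the oscillation on the corners of $q$.

\begin{lemma}\label{lem:ridge}
There is a generator $G$, symmetric in the planes $x_1=\frac12$ and $x_2=\frac12$, to which the datum $x_2$ has an extension of energy at most $1/36$.
\end{lemma}

\begin{proof}
Let $h=100$, $m=h+1$, and let $M$ be large and odd. We scale the square and the datum by $M$. On $[0,M]^2$ erect the ridges
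\[
[m,M-m]\times[k,k+1]\times[0,h],\qquad k=m,\ m+2,\ \dots,\ M-m-1,
\]
and replace the base of each by its other five faces. This is a scaled $M$-generator with the stated symmetries. Put
\[
u(x)=x_2+(-1)^{x_2-m}\Big(\frac{x_3}h-\frac12\Big)
\]
at the vertices with $m\le x_1,x_2\le M-m$, and $u(x)=x_2$ at the others. Then $u$ is constant on the top of each ridge and on each floor between two ridges. The long walls contain at most $hM^2$ squares, each with oscillation $1/h$. The margin and the short walls contain at most $(4m+h)M$ squares, each with oscillation at most $2$. After scaling back, the energy is at most $1/h+4(4m+h)/M$.
\end{proof}

Let $L$ be the number of squares of $G$. Every datum of oscillation at most $1$ has an extension to $G$ of energy at most $L$: take any extension with values between the extreme values of the datum.

\begin{lemma}\label{lem:flat}
Let $\epsilon>0$. For all large $N$, every datum of oscillation at most $1$ has an extension to the flat $N$-generator that has oscillation at most $3/N$ on each small square and is axial on all but $\epsilon N^2$ of them.
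\end{lemma}

\begin{proof}
Let $b$ be the bilinear interpolation of the datum. It is $2$-Lipschitz in the maximum norm. For a positive integer $m$ put
\[
w(z)=\min_p\big(b(p)+2\|z-p\|_\infty\big),\qquad u(z)=\min\big(w(z),\ b(z)+\dist(z,\partial[0,1]^2)\big),
\]
where $p$ runs over $[0,1]^2\cap\frac1m\Z^2$. Then $b\le w\le b+2/m$. So $u=b$ on the boundary, and $u=w$ at distance at least $2/m$ from it. Also $u$ is $3$-Lipschitz in the maximum norm.

The function $w$ is formed by maxima and minima from at most $4(m+1)^2$ affine functions, each depending on one coordinate. Distinct ones coincide only on $O(m^4)$ lines. So $u$ is axial on every small square that misses these lines and has distance at least $2/m$ from the boundary. The other squares form a fraction $O(1/m+m^4/N)$ of all. Choose first $m$ and then $N$ large.
\end{proof}

\subsection{Proof of Theorem \ref{thm:3}}
Let $\epsilon=1/(36L)$ and take $N$ as in Lemma \ref{lem:flat}. We also require $N\ge2L'$, where $L'$ is a Lipschitz constant for the inverse of the PL homeomorphism $[0,1]^2\to G$ chosen in Section \ref{sec:snow}.

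We construct the surfaces $\SC_j$ together with a function $u$ on their vertices, starting with $u=x_1$ on the cube. If $j$ is even, replace each $j$-square by the flat $N$-generator, and extend $u$ by a scaled version of Lemma \ref{lem:flat}. If $j$ is odd, replace each $j$-square by $G$. Where the datum is axial, place the ridges parallel to the sides on which it is constant, and use Lemma \ref{lem:ridge}. Elsewhere use any placement and the bound $L$. The extensions agree on common edges. The sums $e_j=\sum_Q(\osc_Qu)^2$ over all $j$-squares satisfy
\[
e_{j+2}\le9\big(\tfrac1{36}+\epsilon L\big)e_j=\tfrac12e_j\qquad\text{for even }j.
\]

The resulting snowsphere $\SC$ is a topological sphere. Indeed, the maps $g_j=h_j\circ\dots\circ h_1|_{\SC_0}$ converge uniformly to a continuous map $g$ onto $\SC$. If $g_j(x)$ lies in a $j$-square $Q$, then $g(x)\in X(Q)$. The preimage of a $2j$-square under $g_{2j}$ has diameter at most $\sqrt2(L')^j\delta_{2j}\le\sqrt2\cdot2^{-j}$. So distinct points of $\SC_0$ are eventually mapped into disjoint squares, and $g$ is injective by \eqref{eq:sep}.

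Suppose that $f\colon\SC\to\SB^2$ is an $\eta$-quasisymmetric homeomorphism. Let $I_0$ and $I_1$ be edges of the cube in the planes $x_1=0$ and $x_1=1$. Then $u=i$ at all vertices on $I_i$. Fix a large $j$. For each $j$-square $Q$ choose a corner $v_Q$, and put
\[
B_Q=f\big(\SC\cap B(v_Q,4\delta_j)\big),\qquad s_Q=\diam B_Q.
\]
The sets $B_Q$ have bounded overlap, and $B_Q$ has area $\lesssim s_Q^2$. Since $X(Q)\subset B(v_Q,2\delta_j)$, the distance from $f(X(Q))$ to $\SB^2\setminus B_Q$ is at least $s_Q/(2\eta(3))$. Put
\[
\varrho_j=2\eta(3)\sum_Q\frac{\osc_Qu}{s_Q}\,\mathbf 1_{B_Q}.
\]

Let $\gamma$ be a rectifiable path from $f(I_0)$ to $f(I_1)$. It is contained in no $B_Q$. By \eqref{eq:sep} and connectedness, the squares $Q$ for which $f(X(Q))$ meets $\gamma$ contain a chain without repetitions from $I_0$ to $I_1$. The oscillations of $u$ along this chain add up to at least $1$. Hence $\int_\gamma\varrho_j\,ds\ge1$. On the other hand,
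\[
\int_{\SB^2}\varrho_j^2\lesssim\eta(3)^2e_j\longrightarrow0
\]
along even $j$. So the paths joining the continua $f(I_0)$ and $f(I_1)$ have conformal modulus zero. This is impossible for nondegenerate continua in $\SB^2$. \qed

\section{Open Problems}

We do not know whether Theorem \ref{thm:2} holds for $n=4$, where the approximation theorem of Tukia and V\"ais\"al\"a is not available. In the other dimensions our bound for $K$ comes from compactness, and an explicit bound would be of interest.

The example of Section \ref{sec:ex} chooses its placements square by square. Is there a self-similar snowsphere, with one generator and one fixed rule of placement, that is not a quasisphere? By Theorem 1B this depends only on whether it has a quasisymmetric parametrization.

\begin{thebibliography}{CFKP03}

\bibitem[Ahl63]{Ah} L.~V. Ahlfors, \emph{Quasiconformal reflections}, Acta Math. \textbf{109} (1963), 291--301.

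\bibitem[AV96]{AV} P.~Alestalo and J.~V\"ais\"al\"a, \emph{Uniform domains of higher order II}, Ann. Acad. Sci. Fenn. Math. \textbf{21} (1996), 411--437.

\bibitem[Bin61]{Bi} R.~H. Bing, \emph{A surface is tame if its complement is $1$-ULC}, Trans. Amer. Math. Soc. \textbf{101} (1961), 294--305.

\bibitem[BK02]{BK} M.~Bonk and B.~Kleiner, \emph{Quasisymmetric parametrizations of two-dimensional metric spheres}, Invent. Math. \textbf{150} (2002), 127--183.

\bibitem[BM17]{BM} M.~Bonk and D.~Meyer, \emph{Expanding Thurston maps}, Math. Surveys Monogr. 225, Amer. Math. Soc., 2017.

\bibitem[Bro62]{Br} M.~Brown, \emph{Locally flat imbeddings of topological manifolds}, Ann. of Math. \textbf{75} (1962), 331--341.

\bibitem[CFKP03]{CFKP} J.~W. Cannon, W.~J. Floyd, R.~Kenyon and W.~R. Parry, \emph{Constructing rational maps from subdivision rules}, Conform. Geom. Dyn. \textbf{7} (2003), 76--102.

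\bibitem[CFP06]{CFP} J.~W. Cannon, W.~J. Floyd and W.~R. Parry, \emph{Expansion complexes for finite subdivision rules II}, Conform. Geom. Dyn. \textbf{10} (2006), 326--354.

\bibitem[Cer73]{Ce} A.~V. \v{C}ernavski\u{\i}, \emph{The identity of local flatness and local simple connectedness for imbeddings of $(n-1)$-dimensional into $n$-dimensional manifolds when $n>4$}, Mat. Sb. \textbf{91} (1973), 279--286.

\bibitem[Con71]{Co} R.~Connelly, \emph{A new proof of Brown's collaring theorem}, Proc. Amer. Math. Soc. \textbf{27} (1971), 180--182.

\bibitem[Cra70]{Cr} R.~Craggs, \emph{Small ambient isotopies of a $3$-manifold which transform one embedding of a polyhedron into another}, Fund. Math. \textbf{68} (1970), 225--248.

\bibitem[Dav73]{Da} R.~J. Daverman, \emph{Locally nice codimension one manifolds are locally flat}, Bull. Amer. Math. Soc. \textbf{79} (1973), 410--413.

\bibitem[DV09]{DV} R.~J. Daverman and G.~A. Venema, \emph{Embeddings in manifolds}, Grad. Stud. Math. 106, Amer. Math. Soc., 2009.

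\bibitem[Eff65]{Ef} E.~G. Effros, \emph{Transformation groups and $C^*$-algebras}, Ann. of Math. \textbf{81} (1965), 38--55.

\bibitem[Ham05]{Ha} D.~H. Hamilton, \emph{Mapping theorems}, arXiv:math/0509703.

\bibitem[Hei01]{He} J.~Heinonen, \emph{Lectures on analysis on metric spaces}, Springer, 2001.

\bibitem[HY95]{HY} J.~Heinonen and S.~Yang, \emph{Strongly uniform domains and periodic quasiconformal maps}, Ann. Acad. Sci. Fenn. Ser. A I Math. \textbf{20} (1995), 123--148.

\bibitem[Mar80]{Ma} O.~Martio, \emph{Definitions for uniform domains}, Ann. Acad. Sci. Fenn. Ser. A I Math. \textbf{5} (1980), 197--205.

\bibitem[Mey02]{Me0} D.~Meyer, \emph{Quasisymmetric embedding of self similar surfaces and origami with rational maps}, Ann. Acad. Sci. Fenn. Math. \textbf{27} (2002), 461--484.

\bibitem[Mey10]{Me} D.~Meyer, \emph{Snowballs are quasiballs}, Trans. Amer. Math. Soc. \textbf{362} (2010), 1247--1300; arXiv:0810.2711.

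\bibitem[Nta25]{Nt} D.~Ntalampekos, \emph{Characterization of quasispheres via smooth approximation}, arXiv:2502.10006.

\bibitem[PS74]{PS} T.~M. Price and C.~L. Seebeck, \emph{Somewhere locally flat codimension one manifolds with $1$-ULC complements are locally flat}, Trans. Amer. Math. Soc. \textbf{193} (1974), 111--122.

\bibitem[TV81]{TV} P.~Tukia and J.~V\"ais\"al\"a, \emph{Lipschitz and quasiconformal approximation and extension}, Ann. Acad. Sci. Fenn. Ser. A I Math. \textbf{6} (1981), 303--342.

\bibitem[TV82]{TV2} P.~Tukia and J.~V\"ais\"al\"a, \emph{Quasiconformal extension from dimension $n$ to $n+1$}, Ann. of Math. \textbf{115} (1982), 331--348.

\bibitem[V\"ai85]{Va} J.~V\"ais\"al\"a, \emph{Quasim\"obius maps}, J. Analyse Math. \textbf{44} (1984/85), 218--234.

\end{thebibliography}

\end{document}
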